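\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{construct}[thm]{Construction}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{thm}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bH}{\mathbb H}
\newcommand{\bK}{\mathbb K}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\one}{\mathbf 1}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Spec}{Spec}
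\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Th}{Th}

\begin{document}

\title{The Motivic Stable Adams Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14F42, 55Q50, 55R15, 14F35}
\keywords{stable Adams conjecture, motivic $J$-homomorphism, \'etale homotopy theory}

\begin{abstract}
We determine when the motivic $J$-homomorphism, completed at an odd prime $\ell$, is invariant under the Adams operations as a map of sheaves of spectra. Over a field $F$ of characteristic different from $\ell$, this holds if and only if the number $\ell$ has a compatible system of $\ell$-power roots in $F$. Thus the motivic form of the Stable Adams Conjecture is true over $\bC$ and $\bR$, but over a number field it is false for every $\psi^k$ with $k\neq 1$. On Hermitian $K$-theory it is true over $\bZ[1/\ell]$. The main tool is a uniqueness theorem for the multiplicative structure of the universal sphere bundles, which also gives a new proof of the topological Stable Adams Conjecture at all primes.
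\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Adams Conjecture \cite{Adams}, proved by D. Quillen \cite{Quillen} and D. Sullivan \cite{Sul}, says that the Adams operation $\psi^k$ does not change the stable spherical fibration of a vector bundle once $k$ is inverted. It has been refined in two directions. The Stable Adams Conjecture asserts this invariance for the complex $J$-homomorphism as a map of spectra. It is a theorem of E. Friedlander \cite{F23}, \cite{F26}; see also P. Bhattacharya and N. Kitchloo \cite{B-K}. The Motivic Adams Conjecture asserts the invariance for the motivic Thom spectrum of an individual algebraic vector bundle. It was proved over fields, with the exponential characteristic inverted, by A. Ananyevskiy, E. Elmanto, O. R\"ondigs and M. Yakerson \cite{AERY}.

The motivic $J$-homomorphism is itself a map of sheaves of spectra \cite[\S 16]{B-H}, so these two theorems have an evident common refinement. We settle it at odd primes. It turns out to depend on the arithmetic of the ground field.

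Let $\ul K$ denote algebraic $K$-theory with its rank $0$ part localized at $\ell$, and let $\mathbf{Pic}$ denote the sheaf of spherical fibrations for the $(\ell,\eta)$-completed motivic sphere. Precise definitions are in Section \ref{sec:J}. A \emph{compatible system of roots} of a unit $u$ is a sequence $u_0=u,u_1,u_2,\dots$ with $u_{n+1}^\ell=u_n$. Our main result, proved as Theorem \ref{thm:main} and Corollary \ref{cor:main}, is the following.

\begin{thm}\label{thm:A}
Let $\ell$ be an odd prime and $F$ a field of characteristic different from $\ell$. For an integer $k$ prime to $\ell$, consider the maps
$$J_\ell,\ J_\ell\circ\psi^k:\ \ul K\ \to\ \mathbf{Pic}$$
of sheaves of spectra on smooth $F$-schemes.
\begin{enumerate}
\item If $\ell$ has a compatible system of roots in $F$, these maps are homotopic for every $k$.
\item If they are homotopic for a given $k$, then $\ell^{k-1}$ has a compatible system of roots in $F$.
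\end{enumerate}
In particular, they are homotopic for all $k$ if and only if $\ell$ has a compatible system of roots in $F$.
\end{thm}

Over $\bQ$ the conjecture therefore fails even for $k=-1$: the Thom spectra of a bundle and of its dual cannot be identified coherently with respect to direct sums. The reason is elementary. In the regular representation of a group of order $\ell$, the invariant vector $(1,\dots,1)$ and the invariant covector $(1,\dots,1)$ pair to $\ell$ rather than to $1$.

Duality accounts for the entire obstruction, as the next statement shows. It is also part of Theorem \ref{thm:main}.

\begin{thm}\label{thm:B}
Let $\ell$ be odd and $k$ prime to $\ell$. Over $\bZ[1/\ell]$, the maps $J_\ell$ and $J_\ell\circ\psi^k$ become homotopic when restricted to symplectic or to orthogonal $K$-theory.
\end{thm}

The positive results rest on a rigidity theorem in topology, which is Theorem \ref{thm:rigid} below.

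\begin{thm}\label{thm:C}
Let $\ell$ be any prime, and let $M$ be the $E_\infty$-space $\coprod_n BU(n)_\ell$ or $\coprod_n BSp(n)_\ell$. Let $J$ be the symmetric monoidal functor $V\mapsto S^V$ from $M$ to $\ell$-complete spectra. For every $E_\infty$-automorphism $\phi$ of $M$, there is a symmetric monoidal equivalence $J\simeq J\circ\phi$ which respects zero sections. In the symplectic case the space of such equivalences is simply connected.
\end{thm}

Applied to Sullivan's Galois automorphisms of $M$, this gives Friedlander's theorem without any use of algebraic spheres. The simple connectivity is what permits descent to $\bZ[1/\ell]$, a scheme of $\ell$-cohomological dimension $2$.

Several ideas come from earlier work. We regard $J$ as a quotient of a commutative algebra by one element and resolve it by cells; this adapts R. Burklund's obstruction theory for quotients \cite{Bur} to the $E_\infty$ setting. The cells are analyzed by means of a theorem of G. Arone and W. Dwyer \cite{A-D} and the Segal Conjecture. The passage between motivic and \'etale cohomotopy in weight $0$ follows M. Levine \cite{Lev}, and T. Bachmann, R. Burklund and Z. Xu \cite{BBX}. The paper \cite{BBX} is the closest to ours. It constructs a Galois equivariant model of the $\ell$-adic $J$-homomorphism and compares it with the motivic one, but not as a map of commutative monoids. Our obstruction lies in that monoid structure.

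We use the language of $\infty$-categories. The prime $\ell$ is odd except in Sections \ref{sec:systems} and \ref{sec:rigid}. We write $X_\ell$ for $\ell$-completion, $\bS$ for the $\ell$-complete sphere spectrum, and $\chi$ for the $\ell$-adic cyclotomic character. We put
$$T_0=\Spec\bZ[1/\ell],\qquad T_\infty=\varprojlim_m\ \Spec\bZ[1/\ell][\ell^{1/\ell^m}].$$
The Kummer class of a unit $u$ on a scheme $T$ is written $[u]\in H^1(T,\bZ_\ell(1))$. Over a field, it vanishes exactly when $u$ has a compatible system of roots.

\section{Profinite \'etale homotopy types}\label{sec:etale}

We begin with the relative form of \'etale homotopy theory that we shall use. General references are \cite{F82} and \cite[App.~E]{SAG}.

\begin{defn}
A sheaf of spaces on the small \'etale site of $T_0$ is \emph{finite} if it is locally constant and its stalks have finitely many nonzero homotopy groups, all of them finite, and $\ell$-groups in degrees $\geq 2$. A \emph{profinite sheaf} $Z$ is a pro-object of finite sheaves; towers will suffice. Its sections $Z(T)$ over a $T_0$-scheme and its stalk $|Z|$ at a geometric point are defined by passing to the limit.
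\end{defn}

Profinite sheaves admit limits, and sections and stalks preserve them. The stalks of $Z$ form a local system on the \'etale homotopy type of $T_0$. We call a construction \emph{Galois equivariant} if it respects this local system, and by default we take stalks at $\Spec\bC$. A section over a field $F$ gives a homotopy fixed point for the absolute Galois group $G_F$, regarded as a discrete group.

\begin{prop}\label{prop:types}
Let $X=BH$, where $H$ is a product of general linear and symplectic groups over $T_0$.
\begin{enumerate}
\item For a profinite sheaf $Z$, the sheaf $U\mapsto\Map(X_U,Z)$ is profinite. It commutes with base change, and its stalk is $\Map(X(\bC),|Z|)$.
\item There is a universal map $X\to X^\wedge$ to a profinite sheaf. We have $|X^\wedge|=X(\bC)_\ell$, and $(-)^\wedge$ preserves products of such stacks.
\end{enumerate}
\end{prop}

\begin{proof}
The geometric fibers of $X$ are simply connected, and their cohomology with $\ell$-torsion coefficients is given by polynomials in Chern classes. These cohomology sheaves are therefore locally constant and finite, commute with base change, and agree with those of $X(\bC)$. Assertion (1) follows by induction on the Postnikov tower of $Z$.

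The object $X^\wedge$ pro-represents the left exact functor $\Map(X,-)$. Its stalk is identified by (1), applied over finite \'etale covers of $T_0$. The claim about products can be checked on stalks.
\end{proof}

Let $\cV=\coprod_n BGL_n$ and $\cV_{Sp}=\coprod_n BSp_{2n}$, commutative monoids under direct sum. The Nisnevich sheafifications of their group completions are $K$ and $KSp$. We shall repeatedly use the bar resolution of the positive rank part of $\cV$ by free commutative monoids. For a commutative monoid $E$, it gives
\begin{equation}\label{eqn:bar}
\Map_{E_\infty}(\cV,E)\ \simeq\ \Tot\ \prod\ \Map(BH,E)^{h\Sigma},
\end{equation}
where each $H$ is a product of general linear groups and each $\Sigma$ is a finite group of permutations. The same formula applies to $\cV_{Sp}$ and to the topological analogues.

It follows that Proposition \ref{prop:types} extends to spaces of $E_\infty$-maps, one component of $E$ at a time. In particular we have profinite sheaves of spectra $K^\wedge$ and $KSp^\wedge$, with stalks $ku_\ell$ and $ksp_\ell$. An endomorphism of $K_{(\ell)}$ induces one of $K^\wedge$.

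\begin{lemma}\label{lem:section}
Let $T$ be $T_0$ or $T_\infty$, and let $Z$ be a profinite sheaf. If $|Z|$ has a simply connected component which is fixed by $\pi_1(T)$, then $Z$ has a section over $T$ through that component.
\end{lemma}

\begin{proof}
Write $Z=\{Z_n\}$. Over $T$, replace each $Z_n$ by the component containing the image of the given one. The groups $\pi_1|Z_n|$ are finite with trivial limit, so they form a pro-trivial system. The obstructions to a section therefore lie in the continuous cohomology groups $H^{i+1}(T,\{\pi_iZ_n\})$ for $i\geq2$.

As $\ell$ is odd, $T$ has $\ell$-cohomological dimension at most $2$. The only remaining group is $\varprojlim^1H^2(T,\pi_2Z_n)$. It vanishes because $H^2(T,-)$ is right exact and a tower of finite sheaves is Mittag-Leffler.
\end{proof}

\section{Sphere systems}\label{sec:systems}

In this section and the next, $\ell$ is any prime and all spectra are $\ell$-complete. Let $\bK$ be $\bC$ or $\bH$, of real dimension $d$. Let $G_n$ be $U(n)$ or $Sp(n)$ accordingly, and put $M=\coprod_n(BG_n)_\ell$.

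We give the category of functors from $M$ to spectra the Day convolution product. This category is graded by rank, and its commutative algebras are the lax symmetric monoidal functors. Let $A$ be the constant functor $\bS$. Let $y$ be the left Kan extension of $\bS$ along the base point $\bK\in (BG_1)_\ell$, and let $e:y\to A$ be adjoint to the identity of $\bS$. Write $A/e$ for the cofiber of the $A$-module map $A\otimes y\to A$.

\begin{defn}
A \emph{sphere system} is a commutative $A$-algebra $R$ satisfying the following conditions.
\begin{enumerate}
\item The lax monoidal functor $R$ is strong monoidal.
\item For some null-homotopy of $y\to A\to R$, the resulting map $A/e\to R$ is an equivalence.
\end{enumerate}
\end{defn}

\begin{ex}\label{ex:J}
The functor $J(V)=S^V$, with the zero sections $S^0\to S^V$, is a sphere system. Indeed, $(A\otimes y)(V)$ is the suspension spectrum of the fiber $S(V)$ of $BG_{n-1}\to BG_n$, with a disjoint base point. Condition (2) is then the cofibration $S(V)_+\to S^0\to S^V$.

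An $E_\infty$-automorphism $\phi$ of $M$ preserves rank, and so it preserves $y$ and $e$ up to equivalence. Hence $J\circ\phi$ is also a sphere system.
\end{ex}

Let $\Pi_n$ be the nerve of the poset of proper nontrivial partitions of $\{1,\dots,n\}$, and let $(-)^\diamond$ denote unreduced suspension. Put $P_1=S^0$ and $P_n=\Sigma\Pi_n^\diamond$ for $n\geq2$, and let $\partial_n$ be the dual of $P_n$. The $P_n$ form the bar construction of the commutative operad \cite{Ching}. Thus the derived indecomposables of a trivial square-zero algebra $\one\oplus X$ are $\bigoplus_{n\geq1}(P_n\otimes X^{\otimes n})_{h\Sigma_n}$.

\begin{prop}\label{prop:tower}
Let $R$ and $R'$ be sphere systems. The space $\Map_A(R,R')$ of $A$-algebra maps is the limit of a natural tower $\cdots\to Z_1\to Z_0=*$. In this tower, $Z_n$ is the fiber of a map $Z_{n-1}\to\Omega^\infty\Sigma D_n$, where
$$D_n=\big(\partial_n\otimes(\Sigma^{-1}R'(\bK))^{\otimes n}\big)^{h\Sigma_n},\qquad \Sigma^{-1}R'(\bK)\simeq S^{d-1}.$$
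The space $Z_1$ consists of the maps from $R$ to $R'$ under $A$ over $(BG_1)_\ell$. Every $A$-algebra map $R\to R'$ is an equivalence.
\end{prop}

\begin{proof}
We construct $A$-algebras $A=R^0\to R^1\to\cdots\to R$ such that $R^n\to R$ is an equivalence in ranks $\leq n$. Given $R^{n-1}$, let $C_n$ be the rank $n$ part of the cofiber of $R^{n-1}\to R$. Form $R^n$ by attaching a commutative cell along $\Sigma^{-1}C_n\to R^{n-1}$. This changes nothing below rank $n$, and in rank $n$ it cones off $\Sigma^{-1}C_n$. Hence $R$ is the colimit of the $R^n$.

Put $Z_n=\Map_A(R^n,R')$. This is the fiber of a map $Z_{n-1}\to\Map(\Sigma^{-1}C_n,R')$, and $Z_1$ is as described.

To identify $C_n$, change base along the projection $A\to\one$ onto rank $0$. The cell structure shows that $C_n$ is the rank $n$ part of the indecomposables of $R\otimes_A\one$. By condition (2), $R\otimes_A\one\simeq\one\oplus\Sigma y$. An algebra concentrated in ranks $0$ and $1$ is a trivial square-zero algebra. Therefore
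$$C_n\simeq(P_n\otimes(\Sigma y)^{\otimes n})_{h\Sigma_n}.$$
The spectrum of maps from $y^{\otimes n}$ to $R'$ is $R'(\bK^n)$. By condition (1), this is $\Sigma_n$-equivariantly $R'(\bK)^{\otimes n}$. So the spectrum of maps from $C_n$ to $R'$ is $D_n$.

Finally, in rank $1$ condition (2) makes $R$ and $R'$ fibrations with fiber $S^d$ whose Euler classes generate $H^d(BG_1,\bF_\ell)$. A map under $A$ preserves Euler classes, so its degree on fibers is prime to $\ell$. It is thus an equivalence in rank $1$, and by condition (1) in all ranks.
\end{proof}

\section{Rigidity of sphere systems}\label{sec:rigid}

The spectra $D_n$ are homotopy fixed point spectra, so their connectivity is not evident. It comes from the Segal Conjecture.

\begin{prop}\label{prop:layers}
Let $j$ be a positive odd integer and let $D_n=(\partial_n\otimes(S^j)^{\otimes n})^{h\Sigma_n}$.
\begin{enumerate}
\item We have $\pi_iD_n=0$ for $i\leq j-2$.
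\item Suppose that $\ell$ is odd, $j=1$ and $n\geq2$. Then $\pi_0D_n=\pi_1D_n=0$, with the single exception $\pi_0D_\ell\cong\bZ_\ell$. A self-map of $S^1$ of degree $u$ acts on $\pi_0D_\ell$ by $u$.
\end{enumerate}
\end{prop}

\begin{proof}
The case $n=1$ is clear, so assume $n\geq2$. Let $\rho$ be the real permutation representation of $\Sigma_n$. Then $D_n$ is the dual of $(P_n\wedge S^{-j\rho})_{h\Sigma_n}$.

We use \cite[Thm 1.1]{A-D}, which says the following for odd $j>0$. The space $(\Pi_n^\diamond\wedge S^{j\rho})_{h\Sigma_n}$ is mod-$\ell$ acyclic unless $n=\ell^a$. If $n=\ell^a$, put $V=\bF_\ell^a$ and let $\cT$ be the Tits building of $GL(V)$. Then the natural map
$$(\cT^\diamond\wedge S^{j\rho})_{h(V\rtimes GL(V))}\ \to\ (\Pi_n^\diamond\wedge S^{j\rho})_{h\Sigma_n}$$
is a mod-$\ell$ equivalence. By the Thom isomorphism, both assertions remain true with $-j$ in place of $j$. Thus $D_n=0$ unless $n=\ell^a$, in which case
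$$D_n\simeq\Map\big(\Sigma\cT^\diamond,(S^{j\rho})^{hV}\big)^{hGL(V)}.$$

The space $\Sigma\cT^\diamond$ is a wedge of $a$-spheres. Its homology is the Steinberg module $\St(V)$, which is projective over $\bZ_\ell[GL(V)]$. For any spectrum $Y$ with an action of $GL(V)$, we therefore have
$$\pi_i\Map(\Sigma\cT^\diamond,Y)^{hGL(V)}=\Hom_{GL(V)}(\St(V),\pi_{i+a}Y).$$

By the Segal Conjecture \cite{Car}, $(S^{j\rho})^{hV}$ is the $\ell$-completion of the genuine $V$-fixed point spectrum. Isotropy separation gives it a finite $GL(V)$-equivariant filtration whose layers are
$$\bigvee_{U\subset V,\ \dim U=t}Y_U,\qquad Y_U=(S^{j\rho^U})_{hV/U},\qquad 0\leq t\leq a.$$
The layer of index $t$ is induced from the stabilizer $Q$ of one subspace $U$. Its contribution to $\pi_iD_n$ is $\Hom_Q(\St(V),\pi_{i+a}Y_U)$.

The action of $Q$ on $Y_U$ factors through $GL(V/U)$. The coinvariants of $\St(V)$ under the unipotent radical of $Q$ are $\St(U)\otimes\St(V/U)$. If $t\geq2$, then $\St(U)$ has no nonzero $GL(U)$-coinvariants, because it is irreducible and nontrivial modulo $\ell$. So only $t=0$ and $t=1$ contribute, and they contribute
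\begin{equation}\label{eqn:contrib}
\Hom_{GL(V/U)}(\St(V/U),\pi_{i+a}Y_U).
\end{equation}
The bottom cell of $Y_U$ has dimension $j\ell^{a-t}$. Hence $\pi_iD_n=0$ for $i<j\ell^{a-1}-a$. Since $\ell^{a-1}\geq a$, we have $j\ell^{a-1}-a\geq j-1$. This proves (1).

Now let $\ell$ be odd and $j=1$. The group (\ref{eqn:contrib}) vanishes for $i<\ell^{a-t}-a$, and this bound is at least $2$ except in two cases.

The first is $a=t=1$. Here $Y_U=S^1$, which contributes $\bZ_\ell$ to $\pi_0$ and nothing to $\pi_1$. This $S^1$ is the Tate construction of $(S^1)^{\otimes\ell}$, so the action of a map of degree $u$ is given by naturality of the Tate diagonal.

The second is $\ell=3$, $a=2$, $t=1$, where the bound is $1$. The element $-1\in GL(V/U)$ acts trivially on $\St(V/U)$. It acts by $-1$ on the bottom cell of $Y_U$, since it is a transposition of $\bF_3$. So (\ref{eqn:contrib}) also vanishes for $i=1$. This proves (2).
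\end{proof}

\begin{thm}\label{thm:rigid}
Let $R$ and $R'$ be sphere systems. The space of $A$-algebra equivalences $R\to R'$ is nonempty if $\bK=\bC$, and is nonempty and simply connected if $\bK=\bH$.
\end{thm}

\begin{proof}
Apply Proposition \ref{prop:layers}(1) with $j=d-1$ to the tower of Proposition \ref{prop:tower}. If $d=2$, every fiber of every map $Z_n\to Z_{n-1}$ is nonempty, so the limit is nonempty. If $d=4$, every such fiber is simply connected. Then each $Z_n$ is simply connected and the maps on $\pi_2$ are surjective, so the limit is simply connected.
\end{proof}

Theorem \ref{thm:C} follows from this and Example \ref{ex:J}.

\section{Motivic and \'etale $J$-homomorphisms}\label{sec:J}

From now on $\ell$ is odd. Let $T$ be a quasi-compact, quasi-separated $T_0$-scheme. We work with Nisnevich sheaves of connective spectra on smooth $T$-schemes. Let $\tilde K$ be the fiber of the rank map on $K$, and let $\ul K$ be the pushout of $K\leftarrow\tilde K\to\tilde K_{(\ell)}$.

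\begin{construct}\label{con:mot}
Let $H\bF_\ell$ be motivic cohomology \cite{Sp1}, and put $\one_\ell=\Tot H\bF_\ell^{\otimes\bullet+1}$. Over a noetherian base of finite dimension this is the $(\ell,\eta)$-completed motivic sphere \cite[\S2]{B-O}. Let $\mathbf{Pic}(X)$ be the Picard spectrum of those $\one_\ell$-modules in $SH(X)$ which are locally equivalent to some $\Sigma^{2n,n}\one_\ell$. Thom spectra define a map $K\to\mathbf{Pic}$.

Let $\mathbf g(X)$ consist of the components of $\Omega^\infty\one_\ell(X)$ lying over $1\in H^0(X,\bF_\ell)$. Let $\mathbf B$ be the Nisnevich delooping of $\mathbf g$. The map $K\to\mathbf{Pic}$ extends to $J_\ell:\ul K\to\mathbf{Pic}$, and the restriction of $J_\ell$ to $\tilde K_{(\ell)}$ factors through $\mathbf B$.
\end{construct}

Here is the justification of the last sentence. At each finite stage of the totalization, the kernel of the ring map from $\pi_0$ to $H^0(X,\bF_\ell)$ is nilpotent and contains $\ell$. So $\mathbf g$ is a limit of multiplicative groups with $\ell$-power torsion homotopy. In particular, $\mathbf g$ and $\mathbf B$ are $\ell$-local. The sheaf $\tilde K$ is locally connected, and automorphisms of bundles preserve Thom classes. Thus $\tilde K$ maps to $\mathbf B$, and this map extends uniquely over $\tilde K_{(\ell)}$.

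The sheaf $K$ is stable under pull-back in $T$, and the constructions above are compatible with it. So homotopies between maps out of $K$ or $\ul K$ pull back along any map of base schemes.

\begin{construct}\label{con:et}
Let $\fp$ be the $\ell$-completion of the Picard spectrum of $\bS$, and put $\fb=\tau_{\geq1}\fp$. Then $\fb$ deloops the units of $\bS$ which are congruent to $1$ modulo $\ell$. Let $E$ be the $E_\infty$-space of pairs $(L,a)$, with $L\in\Pic(\bS)$ and $a:\bS\to L$. We regard $\fp$, $\fb$ and the components of $\Pic(\bS)$ and $E$ as constant profinite sheaves.

\'Etale realization is a symmetric monoidal functor from $SH(X)$ to $\ell$-complete \'etale sheaves of spectra \cite{Bach}. It gives compatible maps $\mathbf{Pic}\to\Pic(\bS)$ and $\mathbf B\to\fb$. Applied to Thom spaces with their zero sections, it gives a map of commutative monoids $\cV\to E$, and hence a map
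$$j:K^\wedge\ \to\ \fp .$$
\end{construct}

By the comparison of \'etale and classical topologies, the stalks of $\cV\to E$ and of its restriction to $\cV_{Sp}$ are the sphere systems $J$ of Example \ref{ex:J}. We also note that
\begin{equation}\label{eqn:inj}
[K,\fb]\ \to\ [K,\fp]\quad\text{is injective},
\end{equation}
since there are no nonzero maps from the connective sheaf $K$ to $\Sigma^{-1}H\bZ_\ell$.

The next proposition reduces our positive results to \'etale homotopy theory.

\begin{prop}\label{prop:compare}
Let $T$ be $T_0$ or $T_\infty$. Let $\theta:K\to\tilde K_{(\ell)}$ be a map whose restriction to each $BGL_n$ is the class of a virtual representation. Then $J_\ell\circ\theta:K\to\mathbf B$ is null if and only if its \'etale realization $K\to\fb$ is null.
\end{prop}

\begin{proof}
By (\ref{eqn:bar}), the space of null-homotopies of $J_\ell\circ\theta$ is a limit of spaces of trivializations of Thom spectra. These are Thom spectra of virtual representations $\xi$ of rank $0$, over the stacks $BH$. A trivialization is a point of $\Omega^\infty(\Sigma^\xi\one_\ell)(BH)$ lying over the mod-$\ell$ Thom class. The \'etale null-homotopies have the same description. So it suffices to show that the cofiber $C$ of the map from $(\Sigma^\xi\one_\ell)(BH)$ to its \'etale analogue has $\pi_iC=0$ for all $i\geq0$.

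Let $N$ be a positive tensor power of $MGL$, localized at $\ell$. Its slices are finite sums of spectra $\Sigma^{2n,n}H\bZ_{(\ell)}$, and the connectivity of $f_nN$ tends to infinity \cite{Sp2}. Hence the $H\bF_\ell$-nilpotent completion of $N$ is $\varprojlim_n(N/f_nN)_\ell$. Since $H\bF_\ell$ is an $MGL$-module, $\one_\ell$ is the totalization of these completions over the $MGL$-Adams resolution. The same holds after \'etale realization. The connectivity estimates are uniform over finite \'etale covers of $T_0$, so they apply to $T_\infty$ as well.

We now apply the Thom isomorphism and the calculation of the cohomology of $BH$. They show that $C$ is built by limits and extensions from the cofibers $C_m$ of
$$R\Gamma(T,\bZ/\ell(m))[2m]\ \to\ R\Gamma(T_{et},\mu_\ell^{\otimes m})[2m],\qquad m\in\bZ.$$
It remains to see that each $C_m$ has no homotopy in degrees $\geq0$.

For $m<0$ this is clear, as the source is zero. For $m\geq0$, the Beilinson--Lichtenbaum theorem \cite{Geis} gives $C_m=R\Gamma(T,\tau_{>m}R\epsilon_*\mu_\ell^{\otimes m})[2m]$, where $\epsilon$ is the map from the \'etale to the Zariski site. This settles $m=0$. For $m\geq2$ we get $C_m=0$, since the local rings of $T$ have $\ell$-cohomological dimension at most $2$. For $m=1$, the only group in question is $\pi_0C_1$, the $\ell$-torsion in the Brauer group of $T$. It vanishes by class field theory, because $\ell$ is odd and each field $\bQ(\ell^{1/\ell^r})$ has only one prime above $\ell$.
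\end{proof}

\section{Adams operations}\label{sec:Adams}

Let $k$ be prime to $\ell$. J. Riou \cite[\S5]{Riou} constructs $\psi^k$ as an endomorphism of $KGL[1/k]$ over $\bZ$, inducing the classical operation on vector bundles. He also shows that such endomorphisms are determined by their effect on $K_0$. The duality involution $D$ of $K$ is multiplicative and negates the Bott class, so it extends to $KGL$. Thus $D=\psi^{-1}$, and $D$ commutes with $\psi^k$ up to homotopy.

The map $\psi^k-1$ has rank $0$, so it lifts uniquely to a map $K\to\tilde K_{(\ell)}$. This defines $\psi^k$ on $\ul K$. Put
$$\delta_k=J_\ell\circ(\psi^k-1)\ \in\ [K,\mathbf B]=[\ul K,\mathbf B].$$
The image of $\delta_k$ in $[\ul K,\mathbf{Pic}]$ is $J_\ell\circ\psi^k-J_\ell$. Since $D$ and $\psi^k$ commute,
\begin{equation}\label{eqn:cocycle}
\delta_k\circ(D-1)=\delta_{-1}\circ(\psi^k-1).
\end{equation}

We recall some standard facts about operations in $\ell$-adic $K$-theory (see \cite{MST}). An endomorphism of $ku_\ell$ or of $ksp_\ell\simeq ko_\ell$ is determined by its effect on homotopy groups. Moreover $[\Sigma^iksp_\ell,ksp_\ell]=KO_\ell^{-i}(KO)$ vanishes for $i=1,2$. The operation $\psi^k$ acts on $\pi_{2i}|K^\wedge|$ by $k^i$, and a Galois element $\sigma$ acts by $\chi(\sigma)^i$.

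To use Theorem \ref{thm:rigid} we need an unstable form of $\psi^k$ defined over $T_0$. The symplectic groups are rigid enough to provide one.

\begin{lemma}\label{lem:JMO}
Let $M=\coprod_nBSp(n)_\ell$. The space of rank preserving $E_\infty$-maps $M\to M$ which act by $k^{2i}$ on each $H^{4i}(BSp(n),\bZ_\ell)$ is contractible.
\end{lemma}

\begin{proof}
The space is nonempty, since $\chi$ is surjective and Galois elements act on $|\cV_{Sp}^\wedge|=M$ by $E_\infty$-maps. A self-equivalence of $BSp(n)_\ell$ is determined up to homotopy by its effect on $\bZ_\ell$-cohomology \cite[Thm 1.1]{AGMV}. So all the maps in question have the same underlying homotopy classes $\phi_n$.

By (\ref{eqn:bar}), our space is then a limit of components of spaces $\Map(BH,BSp(n)_\ell)$. Here $H=\prod Sp(n_i)$ with $\sum n_i=n$, and the component is that of $\phi_n\circ\iota$, where $\iota$ is the block inclusion. Since $\phi_n$ is an equivalence, it suffices to show that the component of $\iota$ is contractible.

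We use the following results of \cite{JMO}. Up to mod-$\ell$ equivalence, $BH$ is the homotopy colimit of the spaces $BP$, where $P$ runs over the $\ell$-stubborn subgroups of $H$. Each such $P$ is a product of $\ell$-stubborn subgroups $P_i\subset Sp(n_i)$. For a compact connected group $G\supset P$, the component of the inclusion in $\Map(BP,BG_\ell)$ is $BC_G(P)_\ell$.

The group $P_i$ fixes no nonzero vector of $\bH^{n_i}$. Otherwise it would commute with a copy of $Sp(1)$. This copy would lie in $P_i$, since $P_i$ has finite index in its normalizer. But the identity component of $P_i$ is a torus.

It follows that the $P$-modules $\bH^{n_i}$ have no irreducible constituent in common, so that $C_{Sp(n)}(P)=C_H(P)$. Passing to the limit over $P$, the component of $\iota$ is equivalent to the identity component of $\Map(BH,BH_\ell)$. That component is $BZ(H)_\ell$ by \cite{JMO} and \cite[Thm 1.3]{D-W}. It is contractible because the center of $H$ is a $2$-group.
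\end{proof}

\begin{prop}\label{prop:selfdual}
Over $T_0$ we have $j\circ(\psi^k-1)\circ(1+D)=0$ in $[K,\fp]$.
\end{prop}

\begin{proof}
Let $c:KSp\to K$ be the forgetful map and $h:K\to KSp$ the hyperbolic map. Then $ch=1+D$ and $Dc=c$. We apply Lemma \ref{lem:section} three times.

First, consider the profinite sheaf of $E_\infty$-maps $\cV_{Sp}\to\cV_{Sp}^\wedge$. The component described in Lemma \ref{lem:JMO} is contractible. It is Galois stable, since the Galois group acts on cohomology by scalars. We obtain an $E_\infty$-automorphism $\phi$ of $\cV_{Sp}^\wedge$ over $T_0$. It induces an automorphism of $KSp^\wedge$, which we also call $\phi$.

Second, consider the sheaf of homotopies between the map $\cV_{Sp}^\wedge\to E$ and its composition with $\phi$. Its stalk is the space of $A$-algebra equivalences $J\simeq J\circ\phi$, which is simply connected by Theorem \ref{thm:rigid}. Hence $jc\phi=jc$ over $T_0$.

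Third, the endomorphisms $h\psi^kc$ and $2\phi$ of $KSp^\wedge$ both act on $\pi_{4i}$ of the stalk by $2k^{2i}$. By the facts recalled above, the sheaf of homotopies between them has a nonempty, simply connected stalk. Hence $h\psi^kc=2\phi$ over $T_0$.

Now $2\psi^kc=\psi^kchc=ch\psi^kc=2c\phi$. As $2$ is invertible, $j\psi^kc=jc\phi=jc$. Composing with $h$ gives the result.
\end{proof}

\section{Duality and the Kummer class of $\ell$}\label{sec:Kummer}

By (\ref{eqn:cocycle}) and Proposition \ref{prop:selfdual}, what remains is to understand $\delta_{-1}$. We first show that it can be killed by extracting roots of $\ell$.

\begin{prop}\label{prop:dual}
Over $T_\infty$ we have $j\circ D=j$.
\end{prop}

\begin{proof}
For a line bundle $L$, inversion $L-0\cong L^\vee-0$ gives an equivalence $\Th(L)\simeq\Th(L^\vee)$ respecting zero sections. Let $Z$ be the profinite sheaf of those homotopies between $\cV\to E$ and its composition with $D$ which restrict to this equivalence on $B\bG_m$.

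The stalk $|Z|$ is a fiber of the map $\Map_A(J,J\circ D)\to Z_1$ of Proposition \ref{prop:tower}. By Proposition \ref{prop:layers}, it is nonempty, its components are simply connected, and they form a torsor under $\pi_0D_\ell$. The Galois group acts on the Thom space of a line with degree $\chi$. So $\pi_0D_\ell=\bZ_\ell(1)$, by Proposition \ref{prop:layers}(2).

The same calculation identifies $\bZ_\ell(1)$ with the profinite group of components of those automorphisms of $J$ which are the identity in rank $1$. Thus $\pi_0|Z|$ is a continuous torsor, with a class in
$$H^1(T_0,\bZ_\ell(1))=\bZ[1/\ell]^\times\otimes\bZ_\ell=\bZ_\ell\cdot[\ell].$$
This class vanishes on $T_\infty$. So some component of $|Z|$ is fixed by $\pi_1(T_\infty)$, and Lemma \ref{lem:section} applies.
\end{proof}

We now show that the obstruction is really present, even for homotopies which ignore zero sections. For the rest of this section we work with stalks.

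Let $M=|\cV^\wedge|$ and $\bT=|\bG_m^\wedge|=K(\bZ_\ell(1),1)$. Let $L$ be the tautological line over $B\bT$, and let $q:B\bT\to B\bT$ classify $L^\ell$. Define $\cR$ by the fiber sequence
$$\cR\ \to\ \Map(B\bT,\Pic(\bS))\ \stackrel{q^*}{\to}\ \Map(B\bT,\Pic(\bS)).$$
Scalar multiplication on the sphere bundle $S^{L^\vee}$, followed by the boundary map of this sequence, gives a Galois equivariant map
$$s:\bT\ \to\ GL_1(\bS^{h\bT})\ \to\ \cR.$$

\begin{lemma}\label{lem:R}
The map $s$ induces an isomorphism $\bZ_\ell(1)\cong\pi_1\cR$.
\end{lemma}

\begin{proof}
By \cite[Lem II.4.2]{N-S} and the Segal Conjecture for $\mu_\ell$, there is an $\ell$-adic cofiber sequence
$$\Sigma\bS_{h\bT}\ \to\ \bS^{h\bT}\ \to\ (\bS^{t\mu_\ell})^{h(\bT/\mu_\ell)}\simeq\bS^{h(\bT/\mu_\ell)},$$
whose first map is the norm. It is split by $q^*$. So $q^*$ is injective on homotopy groups, and $\pi_1\cR\cong\pi_1\Sigma\bS_{h\bT}=\bZ_\ell$.

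To find the class of $s$, put $W=L^\vee$ and apply $\Map(-,S^W)^{h\bT}$ to the cofibration $S^0\to S^W\to\Sigma S(W)_+$. The last term gives a map $S^1\to\bS^{h\bT}$. By Atiyah duality for $S(W)$, this is the restriction of the norm to the bottom cell.

The loop of scalar multiplications is constant on $S^0$, so it comes from $\pi_1S^1=\pi_2S^W$. It sweeps a ray of $W$ once around the origin, and so it is a generator of that group.
\end{proof}

Let $\cN\subset\Map_{E_\infty}(M,\Pic(\bS))$ be the union of the components containing the integer multiples of $J$. It contains $J\circ D$ by Theorem \ref{thm:rigid}.

\begin{construct}\label{con:Theta}
There is a Galois equivariant additive map $\Theta:\cN\to\cR$, defined as follows.
\end{construct}

Let $C$ be the cyclic group of order $\ell$, with regular representation $\rho$. By the Segal Conjecture, the Tate construction $(-)^{tC}$ is symmetric monoidal on virtual representation spheres of $C$, and it sends $S^W$ to $S^{W^C}$. Also, the Tate diagonal $X\to(X^{\otimes\ell})^{tC}$ is an equivalence for every invertible $X$.

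Over $\bZ[1/\ell,\mu_\ell]$ the representation $\rho$ is the sum of the characters $\lambda:C\to\mu_\ell$. We take $\sum_g\lambda(g)^{-1}g$ as the basis vector of the summand $\lambda$. The Galois group permutes these vectors, and the trivial summand has basis vector $(1,\dots,1)$.

Let $f\in\cN$. The monoidal structure of $f$ gives equivalences over $B\bT\times BC$,
$$f(L)^{\otimes\ell}\ \simeq\ f(L\otimes\rho)\ \simeq\ f(L)\otimes\bigotimes_{\lambda\neq1}f(L\otimes\lambda).$$
Here $C$ permutes the factors on the left, and acts trivially on the factor $f(L)$ on the right. Apply $(-)^{tC}$ over each point of $B\bT$, use the Tate diagonal on the left, and cancel $f(L)$. The result is a trivialization $t_f$ of $\bigotimes_{\lambda\neq1}f(L\otimes\lambda)^{tC}$.

Let $\Lambda_f$ be the Tate construction of $f(L)$ along the fibers $B\mu_\ell$ of $q$. For $\lambda\neq1$, the map $B\bT\times BC\to B\bT$ classifying $L\otimes\lambda$ exhibits $B\bT\times BC$ as the pull-back of $q$ along $q$. Hence $f(L\otimes\lambda)^{tC}\simeq q^*\Lambda_f$. We set
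$$\Theta(f)=\Big(\bigotimes_{\lambda\neq1}\Lambda_f,\ t_f\Big)\ \in\ \cR.$$
Each step is natural in the geometric point and takes sums of maps to tensor products.

\begin{lemma}\label{lem:Theta}
As Galois homotopy fixed points of $\cR$, we have $\Theta(J)=0$ and $\Theta(J\circ D)=\pm s(\ell)$. Here $\ell\in\bG_m(T_0)$ is regarded as a homotopy fixed point of $\bT$.
\end{lemma}

\begin{proof}
In both cases the zero section trivializes $\Lambda_f$, because $\mu_\ell$ fixes no nonzero vector of $L$ or $L^\vee$. So $t_f$ is an automorphism of $f(L)$ which compares two identifications of $f(L)$ with $f(L\otimes\rho)^{tC}$. Both are induced by linear maps of bundles, since the Tate diagonal of a Thom space is induced by its diagonal.

For $f=J$, both identifications are induced by the map $L\to L\otimes\rho$ given by the vector $(1,\dots,1)$. So $t_J$ is the identity.

For $f=J\circ D$, the Tate diagonal is induced by the map $L^\vee\to L^\vee\otimes\rho^\vee$ given by the covector $(1,\dots,1)$. The other identification uses the basis dual to our basis of $\rho$. Its invariant member is the covector which takes the value $1$ on $(1,\dots,1)$, namely $(1/\ell,\dots,1/\ell)$. So $t_{J\circ D}$ is multiplication by the scalar $\ell^{\pm1}$ on $S^{L^\vee}$.
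\end{proof}

\begin{prop}\label{prop:necessary}
Let $F$ be a field of characteristic different from $\ell$. If $j\circ\psi^k=j$ over $F$, then $(k-1)[\ell]=0$ in $H^1(G_F,\bZ_\ell(1))$.
\end{prop}

\begin{proof}
Put $Y=\Map(|K^\wedge|,\fb)$. The map $\fb\to\Pic(\bS)$ sends the base component of $Y$ into $\cN$. By Lemma \ref{lem:R}, $\Theta$ therefore induces a Galois equivariant homomorphism
$$\kappa:\pi_1Y\ \to\ \bZ_\ell(1).$$
Precomposition with $\psi^k$ acts on $\pi_1Y$ in the same way as a Galois element $\sigma\in\pi_1(T_0)$ with $\chi(\sigma)=k^{-1}$. Hence $\kappa(x\circ\psi^k)=k^{-1}\kappa(x)$.

The realization of $\delta_{-1}$ is a $G_F$-homotopy fixed point of $Y$. It lies in the base component by Theorem \ref{thm:rigid}, so it determines a class $\gamma\in H^1(G_F,\pi_1Y)$. Its image in $\cN$ is $J\circ D-J$. The fixed point $\ell$ of $\bT=K(\bZ_\ell(1),1)$ has class $[\ell]$. So Lemma \ref{lem:Theta} gives $\kappa(\gamma)=\pm[\ell]$.

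By hypothesis and (\ref{eqn:inj}), the realization of $\delta_k$ vanishes over $F$. Then (\ref{eqn:cocycle}) gives $\gamma\circ\psi^k=\gamma$. Applying $\kappa$ yields $(k^{-1}-1)[\ell]=0$.
\end{proof}

\section{The Motivic Stable Adams Conjecture}\label{sec:main}

We can now assemble the results announced in the introduction.

\begin{thm}\label{thm:main}
Let $\ell$ be an odd prime, $k$ an integer prime to $\ell$, and $T$ a quasi-compact, quasi-separated $\bZ[1/\ell]$-scheme. Consider $J_\ell,\ J_\ell\circ\psi^k:\ul K\to\mathbf{Pic}$ over $T$.
\begin{enumerate}
\item These maps become homotopic on symplectic and on orthogonal $K$-theory.
\item They are homotopic if $\ell$ has a compatible system of roots in $\mathcal O(T)$.
\item If they are homotopic, then $\ell^{k-1}$ has a compatible system of roots in every residue field of $T$.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{prop:selfdual} and (\ref{eqn:inj}), the realization of $\delta_k\circ(1+D)$ vanishes over $T_0$. Proposition \ref{prop:compare} then gives
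\begin{equation}\label{eqn:plus}
\delta_k\circ(1+D)=0
\end{equation}
over $T_0$, and hence over $T$. Let $c$ be the forgetful map from symplectic or orthogonal $K$-theory to $K$. Then $Dc=c$, so $2\delta_k\circ c=0$. Since $\mathbf B$ is $\ell$-local, $\delta_k\circ c=0$. This proves (1).

Subtracting (\ref{eqn:cocycle}) from (\ref{eqn:plus}) gives
$$2\delta_k=-\delta_{-1}\circ(\psi^k-1).$$
Over $T_\infty$ we have $\delta_{-1}=0$, by Proposition \ref{prop:dual}, (\ref{eqn:inj}) and Proposition \ref{prop:compare}. Hence $\delta_k=0$ over $T_\infty$. A compatible system of roots of $\ell$ in $\mathcal O(T)$ is a map $T\to T_\infty$, so (2) follows by pull-back.

For (3), pull the homotopy back to a residue field $F$ and apply \'etale realization. This gives $j\circ\psi^k=j$ over $F$. By Proposition \ref{prop:necessary}, the Kummer class of $\ell^{k-1}$ vanishes. Equivalently, $G_F$ fixes some compatible system of roots of $\ell^{k-1}$.
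\end{proof}

\begin{cor}\label{cor:main}
Let $\ell$ be odd and let $F$ be a field of characteristic different from $\ell$. Then $J_\ell\circ\psi^k\simeq J_\ell$ over $F$ for all $k$ prime to $\ell$ if and only if $\ell$ has a compatible system of roots in $F$. In particular:
\begin{enumerate}
\item The conjecture holds over separably closed fields and over real closed fields.
\item It holds over $\bF_q$ if and only if the order of $\ell$ in $\bF_q^\times$ is prime to $\ell$.
\item Over a number field or a finite extension of $\bQ_\ell$, it fails for every $k\neq1$.
\end{enumerate}
\end{cor}

\begin{proof}
The criterion follows from Theorem \ref{thm:main}(2), and from Theorem \ref{thm:main}(3) with $k=2$. Assertions (1) and (2) are special cases. The fields in (3) carry a discrete valuation which is nonzero on $\ell$, so no nonzero power of $\ell$ is infinitely $\ell$-divisible.
\end{proof}

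\section{Concluding remarks}

The counterexamples do not depend on our choice of completion. A homotopy $J\circ\psi^k\simeq J$ for the motivic sphere with $k$ inverted, or localized at $\ell$, would have an \'etale realization, and Proposition \ref{prop:necessary} would apply to it.

The number $\ell$ is not an $\ell$-th power in $\bQ(\mu_{\ell^\infty})$, so $j\circ D\neq j$ over that field. Consequently the Galois action on the $J$-homomorphism, as a map of spectra, does not factor through the cyclotomic character, although the action on $ku_\ell$ does.

We have not treated the prime $2$, the $\eta$-periodic part of the $\ell$-complete motivic sphere, or bases on which $\ell$ is not invertible. For a single operation $\psi^k$, our two conditions leave a gap when $[\ell]$ is a nonzero class killed by $k-1$. This can happen over a finite field, and we do not prove that the necessary condition is then sufficient.

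\end{document}
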